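\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\iddbar}{\sqrt{-1}\,\partial\bar\partial}
\newcommand{\e}{\epsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title{The Wu-Zheng splitting conjecture without curvature bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K\"ahler manifolds, bisectional curvature, Ricci rank, splitting theorem}
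\subjclass[2020]{Primary 53C55; Secondary 53E30, 53C12}

\begin{abstract}
Wu and Zheng conjectured that the universal cover of a complete K\"ahler manifold $M^n$ with nonnegative holomorphic bisectional curvature is holomorphically isometric to $\C^{n-r}\times N^r$, where $r$ is the Ricci rank. Yu proved this for bounded curvature. We prove the conjecture in full, with no assumption on curvature growth, volume growth, rank or real analyticity. As a consequence, the Ricci rank is constant along every complete K\"ahler-Ricci flow with nonnegative bisectional curvature, bounded or not.
\end{abstract}
\maketitle

\section{Introduction}

The Ricci rank of a K\"ahler metric is the largest rank attained by its Ricci tensor. Cao \cite{Cao} proved the following theorem except for the value of the rank, which was determined by Yu \cite{Yu}.

\begin{thm}[Cao, Yu]\label{thm-cao-yu}
Let $g(t)$, $t\in[0,T)$, be a complete solution with bounded curvature of the K\"ahler-Ricci flow
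\begin{equation}\label{eqn-KR}
\partial_t g_{i\bar j}=-R_{i\bar j}
\end{equation}
on $M^n$. Suppose that $g(0)$ has nonnegative holomorphic bisectional curvature and Ricci rank $r$. Then for $t>0$ the kernel of $R_{i\bar j}$ is a parallel distribution of rank $n-r$, independent of $t$.
\end{thm}

We show that the statement about the rank needs no curvature bound at any time. All manifolds in this paper are connected and all metrics are smooth.

\begin{thm}\label{thm-flow}
Let $g(t)$, $t\in[0,T)$, solve \eqref{eqn-KR} on $M^n$. Suppose that each $g(t)$ is complete with nonnegative holomorphic bisectional curvature, and let $r$ be the Ricci rank of $g(0)$. Then $\rank R_{i\bar j}(x,t)=r$ for all $x\in M$ and $t\in(0,T)$.
\end{thm}

Behind both theorems is a conjecture from \cite{WZ1,WZ2}.

\begin{conjecture}[Wu-Zheng]
If a complete K\"ahler manifold $M^n$ has nonnegative holomorphic bisectional curvature and Ricci rank $r$, then its universal cover has a flat factor $\C^{n-r}$.
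\end{conjecture}

The compact case goes back to Howard-Smyth-Wu \cite{HSW}. Wu and Zheng settled the case of real analytic metrics with $r\le2$. Yu \cite{Yu} deduced the case of bounded curvature from Theorem \ref{thm-cao-yu}. The analogous problem for compact manifolds of nonpositive bisectional curvature was solved by Liu \cite{Liu}, again by the Ricci flow. To our knowledge the conjecture has otherwise remained open. Our main result proves it.

\begin{thm}\label{thm-main}
Let $M^n$ be a complete K\"ahler manifold with nonnegative holomorphic bisectional curvature and Ricci rank $r$. Then the universal cover of $M$ is holomorphically isometric to $\C^{n-r}\times N^r$, and the Ricci curvature of $N$ is positive at some point.
\end{thm}

\begin{cor}
A complete K\"ahler manifold with nonnegative holomorphic bisectional curvature has positive Ricci curvature at some point if and only if its universal cover has no Euclidean de Rham factor.
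\end{cor}

We do not run the K\"ahler-Ricci flow from the given metric. Indeed, Theorem \ref{thm-flow} will be deduced from Theorem \ref{thm-main}. The main step is the following.

\begin{thm}\label{thm-parallel}
Let $M$ be as in Theorem \ref{thm-main}. Then the kernel of the Ricci tensor is parallel on the open set where $\rank R_{i\bar j}=r$.
\end{thm}

The failure of the kernel to be parallel is measured by the nilpotent conullity operators of Wu-Zheng. If these do not vanish, the image of their highest nonzero power is tangent to holomorphic curves that develop onto \emph{algebraic} curves in a Euclidean space. Along such a curve the metric is given by an explicit formula. Completeness of $M$ forces this formula to stay positive definite, and we show that this is incompatible with the sign of the curvature.

To pass from Theorem \ref{thm-parallel} to a global splitting, we adapt Yu's idea of applying the Liouville theorem on a leaf of the Ricci kernel. We replace the K\"ahler-Ricci flow by the Hodge-Laplace heat equation of Ni-Tam \cite{NT2}, and the curvature bound by Ni's Li-Yau-Hamilton inequality \cite{Ni}.

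\section{The Ricci kernel}

In this section and the next, $M$ is as in Theorem \ref{thm-main} and $0<r<n$. We write $TM$ for the holomorphic tangent bundle, $\rho$ for the Ricci form and $S$ for the scalar curvature, and we abbreviate
\[
R[X,Z]=R(X,\cdot,Z,\cdot).
\]
The Bianchi identities say that $R[X,Z]$ and $(\nabla_YR)[X,Z]$ are symmetric in their $(1,0)$ arguments.

Let $\Omega$ be a component of the set where $\Ric$ has rank $r$. On $\Omega$ put $L=\ker\Ric$, $l=n-r$ and $Q=TM/L$. The Hermitian forms $R(\cdot,\cdot,X,\bar X)$ are nonnegative, so $\Ric(T,\bar T)=0$ if and only if $R[T,\cdot]=0$. Thus $L$ is the nullity distribution of the curvature tensor. It is a totally geodesic foliation with flat leaves, and the leaves are complete by a theorem of Ferus \cite{Ferus}. For $T\in L$ define $A_T\in\operatorname{End}Q$ by
\[
A_TX=\nabla_XT \mod L ,
\]
using any extension of $T$ to a section of $L$. The following facts are due to Wu-Zheng \cite{WZ1,WZ2}. We include a proof for completeness.

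\begin{lem}\label{lem-WZ}
The bundle $L$ and the tensor $A$ are holomorphic, every $A_T$ is nilpotent, and
\begin{equation}\label{eqn-sym}
(\nabla_XR)[T,Z]=-R[A_TX,Z]=-R[X,A_TZ].
\end{equation}
\end{lem}

\begin{proof}
Differentiating $R[T,Z]=0$ gives the first equality in \eqref{eqn-sym}, and symmetry gives the second.

Let $B_TX=\nabla_{\bar X}T \bmod L$, an antilinear operator on $Q$. Since $\rho$ is closed,
$\Ric(B_TX,\bar W)=-(\nabla_{\bar X}\Ric)(T,\bar W)$
is symmetric in $X$ and $W$. So $B_T$ has a symmetric matrix in a $\Ric$-unitary basis of $Q$. Hence $\tr B_T^2\ge0$, with equality only if $B_T=0$.

Consider the complete flat curve $\lambda\mapsto\exp(\lambda T+\overline{\lambda T})$ in a leaf. Jacobi fields along geodesics of a leaf are affine in a parallel frame. Therefore the linear holonomy of the foliation from $0$ to $\lambda$ is $I+\lambda(A_T+B_T)$, followed by parallel transport. Its real determinant $f(\lambda)$ is thus a positive polynomial in $\lambda,\bar\lambda$, and expanding gives $\partial_\lambda\partial_{\bar\lambda}\log f(0)=-\tr B_T^2$. Holonomy is multiplicative, so the same computation applies at every $\lambda$, and $\log f$ is superharmonic. On the other hand, the mean of $\log f$ over $|\lambda|=s$ is $(\deg f)\log s+O(1)$ as $s\to\infty$. Hence $f\equiv1$.

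It follows that $B_T=0$, so $L$ is holomorphic, and that $|\det(I+\lambda A_T)|\equiv1$, so $A_T$ is nilpotent. Finally, if $T$ is a holomorphic section of $L$, then $\nabla T$ is holomorphic because $R[T,\cdot]=0$.
\end{proof}

Next we need a lemma on formal maps with nilpotent Jacobian. The commuting vector fields in its proof are a familiar device in the study of polynomial maps \cite{vdE}. We denote by $D$ the trivial connection on $\C^n$.

\begin{lem}\label{lem-alg}
Let $H\in\C[[y_1,\dots,y_n]]^n$ with $H(0)=0$, and let $J=DH$. Suppose that $J^k=0$ for some $k\ge2$, and that $N=J^{k-1}$ has constant rank $m$, that is, $\rank N(0)=m$ and all minors of order $m+1$ vanish.
\begin{enumerate}
\item If $Y\in\im N$ and $Z\in\ker N$ are formal vector fields, then $D_YZ\in\ker N$.
\item There is a germ $\Sigma$ of complex submanifold at $0$, with tangent space $\im N(0)$, which lies in an $m$-dimensional algebraic variety and contains every formal curve $y(z)$ such that $y(0)=0$ and $y'\in\im N(y)$.
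\end{enumerate}
\end{lem}

\begin{proof}
Put $F_\e(y)=H(y)+\e y$ and
\[
G_\e=\e^k(J+\e)^{-1}=\sum_{j=0}^{k-1}(-J)^j\e^{k-1-j},\qquad\text{so that}\quad G_0=\pm N.
\]
The columns of $G_\e$ are vector fields whose derivatives of $F_\e$ are constant. Their brackets therefore annihilate $F_\e$, and so they commute. Setting $\e=0$ gives $(D_{NX}N)Z=(D_{NZ}N)X$, which implies (1).

For (2), let $\Lambda=\C[\e]/(\e^{k-1})$ and
\[
\cW=\{(y,u)\in\C^n\times\Lambda^n:\ \e^{-1}H(\e u)+\e u=y\ \text{ in }\Lambda^n\}.
\]
Only finitely many Taylor coefficients of $H$ occur here, so $\cW$ is an algebraic set. The linearization of its equation is
\[
(\dot y,\dot u)\mapsto(J(\e u)+\e)\dot u-\dot y .
\]
This is onto at the origin, because $\e^jv\equiv(-J(0))^jv$ modulo the image of $J(0)+\e$. Hence $\cW$ is smooth of dimension $n$ near the origin.

Represent $u$ by a polynomial, and let $\e^{d_1},\dots,\e^{d_n}$ be the elementary divisors of $J(\e u)+\e$ over $\C[[\e]]$. The determinant is $\e^n$, so $\sum d_i=n$. The matrix $\e^k(J(\e u)+\e)^{-1}$ is regular and equals $\pm N(0)$ at $\e=0$. So all $d_i\le k$, and exactly $m$ of them equal $k$. The kernel of $J(\e u)+\e$ on $\Lambda^n$ therefore has dimension $\sum\min(d_i,k-1)=n-m$. Thus the projection $(y,u)\mapsto y$ has constant rank $m$ on $\cW$ near the origin. The image of this germ is a germ $\Sigma$ of $m$-dimensional submanifold. It lies in the Zariski closure of the image of the irreducible component of $\cW$ through the origin, and this closure has dimension $m$.

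Now let $y(z)$ be a formal curve as in (2). Write $y'=G_0(y)\zeta'$ with $\zeta(0)=0$, and let $\varphi_\e^\zeta$ be the formal time-one flow of $G_\e\zeta$ for constant $\zeta$. Then $F_\e\circ\varphi_\e^\zeta=F_\e+\e^k\zeta$. Since the columns of $G_0$ commute, $y(z)=\varphi_0^{\zeta(z)}(0)$. Hence
\[
\varphi_\e^{-\zeta(z)}(y(z))=\e\,u(z,\e)
\]
for a formal series $u$ with $u(0,\e)=0$. As $JN=0$, we have $H(y(z))=0$, and so $F_\e(\e u)=\e y-\e^k\zeta$. Thus $(y,u)$ is a formal curve in $\cW$ through the origin, and $y$ lies in $\Sigma$. Every vector of $\im N(0)$ is tangent to such a curve, so $T_0\Sigma=\im N(0)$.
\end{proof}

\section{Proof of Theorem \ref{thm-parallel}}

By Lemma \ref{lem-WZ} it is enough to show that $A=0$ on $\Omega$. We assume the contrary and reach a contradiction in five steps.

Let $k\ge2$ be the least integer such that $A_T^k=0$ for all $T\in L$. Let $m\ge1$ be the largest rank of $A_T^{k-1}$, and let $\cP$ be the open subset of the total space of $L$ where this rank is attained. For $T\in\cP$, let $E_T$ and $K_T$ be the preimages in $TM$ of the image and the kernel of $A_T^{k-1}$. Then $L\subsetneq E_T\subset K_T$, and $E,K$ are holomorphic bundles over $\cP$ of ranks $q=l+m$ and $p=n-m$. By \eqref{eqn-sym},
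\begin{equation}\label{eqn-EK}
R[Y,Z]=0\qquad\text{for }Y\in E_T,\ Z\in K_T .
\end{equation}
We also note that
\begin{equation}\label{eqn-detect}
R(W,\bar X,X',\bar Z)=0\ \text{ for all }X,X'\in TM,\ Z\in K_T\quad\Longrightarrow\quad W\in L.
\end{equation}
To see this, let $X'$ and $Z$ be lifts of $A_T^{k-1}X$ and $A_T^{k-1}W$, and trace over $X$. By \eqref{eqn-sym} we get $\Ric(Z,\bar Z)=0$, so $W\in K_T$. Taking now $Z=W$ and $X'=X$ gives $\Ric(W,\bar W)=0$.

\subsection*{Step 1. A holomorphic distribution on a space of frames}

We use the formal version of Bochner's coordinates \cite{Bochner}. Fix $x_0\in\Omega$, holomorphic coordinates centered at $x_0$, and a local K\"ahler potential $\Phi$. For a smooth function $f$, let $[f]$ be its Taylor series with all antiholomorphic variables set to zero. The series $[\partial_{\bar j}\Phi]-\partial_{\bar j}\Phi(x_0)$ are formal holomorphic coordinates with Jacobian $[g_{i\bar j}]$. Their trivial connection $D$ therefore has Christoffel symbols $[\Gamma_{ij}^s]$. After a linear change we regard them as a formal map $x$ into $T_{x_0}M$ with $dx=I$ at $x_0$.

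We have $[\nabla_XZ]=D_XZ$ for holomorphic vector fields, and likewise for holomorphic fields along a holomorphic curve through $x_0$. In particular, $D_XT\equiv A_TX \bmod L$ for every formal section $T$ of $L$.

Take $T_0\in\cP$ over $x_0$ and any complement $V$ of $L_{x_0}$ in $T_{x_0}M$. There is a unique formal section of $L$ of the form $T=T_0+H(x)$ with $H$ taking values in $V$. The Jacobian $J=DH$ takes values in $V$, annihilates $L$, and corresponds to $A_T$ under $V\cong Q$. So Lemma \ref{lem-alg} applies to $H$, and
\begin{equation}\label{eqn-N}
\ker N=K_T,\qquad \im N=E_T\cap V .
\end{equation}

Let $\cF\subset TM^{\oplus p}$ be the complex manifold of tuples $Z=(Z_1,\dots,Z_p)$ such that $Z_1\in\cP$ and $Z$ is a basis of $K_{Z_1}$. Let $\cH_Z$ be the horizontal lift of $E_{Z_1}$ to $TM^{\oplus p}$ at $Z$.

We claim that $\cH$ is a holomorphic subbundle of $T\cF$. Let $Y\in E_{Z_1}\setminus L$; such vectors span $E_{Z_1}$. Apply the construction above with $T_0=Z_1$ and with $V$ containing $Y$. Then $Y\in\im N(0)$, so $D_YT=JY=0$. By Lemma \ref{lem-alg}(1), the vectors $Z_2,\dots,Z_p$ extend to formal sections of $K_T$ with $D_YZ_\alpha=0$ at $x_0$. Hence the horizontal lift of $Y$ is tangent to $\cF$. Moreover, the lift of a holomorphic section $Y$ of $E$ over $\cF$ has fiber components $-\Gamma_{ij}^sY^iZ_\alpha^j$. Their $\bar\partial$ is given by $R[Y,Z_\alpha]$, which vanishes by \eqref{eqn-EK}. This proves the claim.

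Writing $Y=\sum\theta^\alpha Z_\alpha$ defines a holomorphic map $\theta:\cH\to\C^p$, linear and injective on each fiber.

\subsection*{Step 2. A family of algebraic curves}

Choose a small complex hypersurface $B\subset\Omega$, biholomorphic to a ball, and a holomorphic section $Z$ of $\cF$ over $B$ such that $Z_1,\dots,Z_l$ span $L$, the vectors $Z_1,\dots,Z_q$ span $E_{Z_1}$, and $Z_q$ is transverse to $B$. Near $Z(B)$ there is a unique holomorphic section of $\cH$ on which $(\theta^1,\dots,\theta^q)=(0,\dots,0,1)$.

After shrinking $B$, the flow of this vector field extends $Z$ to a holomorphic map $Z(b,z)$, defined for $b\in B$ and small $z\in\C$. Its projection $\gamma(b,z)$ to $M$ is a coordinate chart. With $Y=\partial_z\gamma$, we have
\begin{equation}\label{eqn-ODE}
Y=\sum_\alpha\partial_z\xi^\alpha\,Z_\alpha\in E_{Z_1},\qquad \nabla_YZ_\alpha=0,
\end{equation}
where $\xi(b,z)$ is holomorphic, $\xi(b,0)=0$ and $(\xi^1,\dots,\xi^q)=(0,\dots,0,z)$. We may assume that $Y\notin L$ throughout the chart.

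For each $b$, the functions $\xi^\alpha(b,\cdot)$ are algebraic. To prove this, apply Step 1 at $\gamma(b,0)$, with $T_0=Z_1(b,0)$ and with $V$ containing $Z_\alpha(b,0)$ for all $\alpha>l$. In the formal coordinates the fields $Z_\alpha(b,z)$ are constant, so the curve $\gamma(b,\cdot)$ is
\[
x(z)=\sum_\alpha\xi^\alpha(b,z)Z_\alpha(b,0)\in V .
\]
The vector $Z_1(b,z)$ lies in $L$ and has the constant value $T_0$, so it equals $T(x(z))$. By \eqref{eqn-N}, $x'(z)\in\im N$. Lemma \ref{lem-alg}(2) shows that $x(z)$ lies in $\Sigma$, which is the graph of an algebraic map over the span of $Z_{l+1}(b,0),\dots,Z_q(b,0)$. The assertion follows.

For fixed $\alpha$ and $d$, the set of $b$ for which the functions $z^i\xi^\alpha(b,z)^j$, $0\le i,j\le d$, are linearly dependent is an analytic subset of $B$. By Baire's theorem it is all of $B$ for some $d$. So $\xi^\alpha$ is algebraic over the field of rational functions of $z$ with coefficients meromorphic on $B$. Let $P_\alpha\in\mathcal O(B)[z,y_\alpha]$ be its minimal polynomial with denominators cleared, and let $\delta(b,z)$ be the product of the leading coefficients and discriminants of the $P_\alpha$. Then
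\[
U=\{(b,z,y):\ \delta(b,z)\ne0,\ P_\alpha(b,z,y_\alpha)=0\text{ for all }\alpha\}
\]
is a finite unramified cover of $\{\delta\neq0\}$. The functions $(b,z)$ are local coordinates on $U$, and $\xi$ extends to $U$ as $\xi=y$.

Fix $(b_0,z_0)$ in our chart with $\delta(b_0,z_0)\ne0$. Let $C$ be the component of $U\cap\{b=b_0\}$ through the point $(b_0,z_0,\xi(b_0,z_0))$, which we simply call $z_0$. Then $C$ is a compact Riemann surface $\overline C$ with finitely many points removed. The functions $\xi^\alpha$ and their partial derivatives restrict to meromorphic functions on $\overline C$.

\subsection*{Step 3. The metric along the curves}

For fixed $z$ and $w$, consider the holomorphic vector field
\[
\eta=\sum_\alpha\bigl(\xi^\alpha(b,z)-\xi^\alpha(b,w)\bigr)Z_\alpha(b,w)
\]
along the hypersurface $b\mapsto\gamma(b,w)$. For a vector $X=X'+c\,\partial_z$ at $(b,z)$, with $X'\in T_bB$, put
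\[
\cA(z,w)X=X'+\nabla_{X'}\eta+c\,\partial_z\eta\ \in\ T_{\gamma(b,w)}M,
\]
where $X'$ is pushed forward by $\gamma(\cdot,w)$. We claim that
\begin{align}
g(\gamma_*X,\bar Z_\alpha)&=g(\cA X,\bar Z_\alpha),\label{eqn-gZ}\\
|\gamma_*X|^2&=|\cA X|^2-R(X',\overline{X'},\eta,\bar\eta).\label{eqn-g}
\end{align}
The left sides are evaluated at $(b,z)$ and the right sides at $(b,w)$.

By \eqref{eqn-ODE}, $g(Z_\alpha,\bar Z_\beta)$ is independent of $z$. This gives \eqref{eqn-gZ} for $X=\partial_z$. Let $X_i=\partial\gamma/\partial b^i$. The function $g(X_i,\bar Z_\alpha)$ is holomorphic in $z$, and
\[
\partial_zg(X_i,\bar Z_\alpha)=g(\nabla_iY,\bar Z_\alpha)=\partial_i\,g(Y,\bar Z_\alpha)=\partial_z\bigl(g(\nabla_i\eta,\bar Z_\alpha)|_w\bigr).
\]
Integrating from $w$ proves \eqref{eqn-gZ}. This in turn gives those components of \eqref{eqn-g} that involve $\partial_z$. For the others, \eqref{eqn-gZ} yields
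\begin{align*}
\partial_zg(X_i,\bar X_j)&=\partial_i\,g(Y,\bar X_j)=\partial_z\partial_i\bigl(g(\eta,\overline{X_j+\nabla_j\eta})|_w\bigr)\\
&=\partial_z\bigl(g(X_i+\nabla_i\eta,\overline{X_j+\nabla_j\eta})-R(X_i,\bar X_j,\eta,\bar\eta)\bigr)\big|_w .
\end{align*}
Here we used that $\overline{X_j+\nabla_j\eta}$ is antiholomorphic in $z$. By Hermitian symmetry the two sides of \eqref{eqn-g} also have the same $\bar z$-derivative. They agree at $z=w$, so \eqref{eqn-g} follows. Only \eqref{eqn-ODE} was used, and not that $\gamma$ is an immersion. Hence both formulas remain valid for every analytic continuation of $Z$ along a path in $C$.

For $w=z_0$, the right side of \eqref{eqn-g} defines a Hermitian form $\hat g$ on all of $U$, possibly indefinite. Its coefficients, and those of the right side of \eqref{eqn-gZ}, are finite sums of terms $a(b)\varphi\bar\psi$, with $a$ smooth and $\varphi,\psi$ holomorphic. So these coefficients and all their partial derivatives are real analytic on $C$.

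Let $h=\det(\hat g_{i\bar j})|_C$, computed in the coordinates $(b,z)$. Let $C_1$ be the component of $\{h\ne0\}$ containing $z_0$. Then $\hat g$ is positive definite near $C_1$.

\subsection*{Step 4. The set $C\setminus C_1$ is discrete}

Near $C_1$, let $\hat\nabla$ and $\hat R$ be the Chern connection and curvature of $\hat g$. Define vector fields $\hat Z_\alpha$ by requiring $\hat g(X,\overline{\hat Z_\alpha})$ to equal the right side of \eqref{eqn-gZ} with $w=z_0$. These objects and their derivatives are real analytic along $C_1$, so identities among them that hold near $z_0$ hold on all of $C_1$. In particular, the map $X\mapsto\hat R[X,\cdot]$ has rank at most $r$ on $C_1$.

We first show that this rank equals $r$ outside a discrete set. Let $X_1,\dots,X_n$ now denote all the coordinate fields, including $\partial_z$. Let $\mu$ be the matrix with entries $\hat R(X_i,\bar X_s,\hat Z_\alpha,\bar X_j)$, with rows indexed by $(i,\alpha,j)$ and columns by $s$. Its rank is at most that of $X\mapsto\hat R[X,\cdot]$, and equals $r$ near $z_0$ by \eqref{eqn-detect}. In our chart, differentiate $R[Y,Z_\alpha]=0$ and use the Bianchi identity, $\nabla_YX_i=\nabla_{X_i}Y$ and $\nabla_YZ_\alpha=0$. This gives
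\[
\partial_zR(X_i,\bar X_s,Z_\alpha,\bar X_j)=-\sum_\beta\partial_z\xi^\beta\,R(\nabla_{X_i}Z_\alpha,\bar X_s,Z_\beta,\bar X_j).
\]
Thus $\partial_z\mu=\Theta\mu$ on $C_1$ for a real analytic matrix $\Theta$. The vector $\nu$ of $r\times r$ minors of $\mu$ satisfies an equation of the same form, and $\nu\not\equiv0$. At a zero $z_1$ of $\nu$, the lowest homogeneous Taylor term of $\nu$ is annihilated by $\partial_z$. So this term is a nonzero constant vector times a power of $\overline{z-z_1}$, and the zero is isolated.

Let $C_2$ be $C_1$ with the zeros of $\nu$ removed. It is connected. Along $C_2$ the kernel $\hat L$ of $X\mapsto\hat R[X,\cdot]$ is a real analytic subbundle of $TU$ of corank $r$. By \eqref{eqn-sym} and analytic continuation, the equation
\begin{equation}\label{eqn-hatA}
(\hat\nabla_X\hat R)[\hat Z_1,\cdot]=-\hat R[\hat AX,\cdot]
\end{equation}
defines a real analytic endomorphism $\hat A$ of $TU/\hat L$ along $C_2$. Both $\hat L$ and $\hat A$ are holomorphic near $z_0$, hence on $C_2$. So $\hat A^{k-1}$ has rank $m$ outside a discrete subset of $C_2$. Removing this subset leaves a connected open set $C_3$ such that $C_1\setminus C_3$ is countable.

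Next we show that the germ of $Z$ at $(b_0,z_0)$ continues analytically, as a map into $\cF$, along every smooth path $c$ in $C_3$ starting at $z_0$. Suppose it continues along $c|_{[0,s]}$ for all $s<s_1$. The continuation satisfies \eqref{eqn-ODE}. By Step 3, $\gamma$ is a local isometry from $\hat g$ to $g$ which carries $\hat Z_\alpha$ to $Z_\alpha$. So $\gamma\circ c$ has finite length on $[0,s_1)$. Since $M$ is complete, it converges to a point $x_1$, and the parallel fields $Z_\alpha$ converge to linearly independent vectors at $x_1$.

Along a sequence $s\to s_1$ the linear isometries $d\gamma$ converge. The limit identifies $\hat R$, $\hat\nabla\hat R$ and $\hat Z$ at $c(s_1)$ with $R$, $\nabla R$ and $\lim Z$ at $x_1$. Therefore $\Ric$ has rank $r$ at $x_1$, and so $x_1\in\Omega$. Comparing \eqref{eqn-hatA} with \eqref{eqn-sym} shows that $\lim Z_1\in\cP$. By continuity of $K$, we get $\lim Z\in\cF$.

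Choose a linear map $\pi:\C^p\to\C^q$ such that $\pi\theta$ is an isomorphism on the fibers of $\cH$ near $\lim Z$. The conditions
\[
\partial_zZ\in\cH,\qquad \pi\theta(\partial_zZ)=\pi\,\partial_z\xi
\]
form a holomorphic ordinary differential equation on $\cF$ with parameter $b$. Its solutions exist on discs of uniform radius for initial data near $\lim Z$ and $(b,z)$ near $c(s_1)$. This continues $Z$ past $c(s_1)$, as required.

Along any such continuation,
\begin{equation}\label{eqn-ric}
\Ric(Y,\bar Y)=-\partial_z\partial_{\bar z}\log h .
\end{equation}
Outside a discrete set, the zero set of $h$ is a regular real analytic curve. Suppose that $\partial C_1$ contains a point of this curve. Then $C_1$ contains a half-disc bounded by an arc on which $h=0$. Near a generic point of the arc, $h=v^jf$, where $v$ is a defining function of the arc, $j\ge1$ and $f\neq0$. So the right side of \eqref{eqn-ric} tends to infinity at that point.

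Since $C_1\setminus C_3$ is countable, some segment in $C_3$ ends at such a point. Continue $Z$ to this segment and then along it. The norm $|Y|^2=\hat g_{z\bar z}$ stays bounded, so $\gamma$ stays in a compact subset of $M$, and the left side of \eqref{eqn-ric} stays bounded. This is a contradiction. Hence $\partial C_1$ is discrete, and $C_1=C\setminus\partial C_1$.

\subsection*{Step 5. The contradiction}

Let $\Delta\subset C_1$ be a small disc around $z_0$ in our chart. For $w\in\Delta$, formula \eqref{eqn-g} with $\hat g$ on the left holds for $z\in\Delta$, and hence for all $z\in C$ by analyticity. The bisectional curvature is nonnegative, so
\[
\hat g(X,\bar X)\le|\cA(z,w)X|^2 .
\]
Let $a_w(z)$ be the determinant of $\cA(z,w)$ in the coordinate frames. Then
\begin{equation}\label{eqn-det}
0<h(z)\le|a_w(z)|^2h(w)\qquad(z\in C_1,\ w\in\Delta).
\end{equation}

The function $a_w$ is meromorphic on $\overline C$, depends continuously on $w$, and satisfies $a_w(w)=1$. By \eqref{eqn-det} and Step 4, its divisor is supported in the countable set $\overline C\setminus C_1$. So only countably many divisors occur as $w$ varies. If $a$ is a meromorphic function with one of these divisors, then the set of $w$ for which $a_w$ has that divisor is
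\[
\{w\in\Delta:\ a_w=a/a(w)\},
\]
which is closed in $\Delta$. By Baire's theorem, one of these sets contains a disc $\Delta'$.

Now \eqref{eqn-det} says that $h(z)/|a(z)|^2\le h(w)/|a(w)|^2$ for all $z,w\in\Delta'$. So $h/|a|^2$ is constant on $\Delta'$, and \eqref{eqn-ric} gives $\Ric(Y,\bar Y)=0$ there. This contradicts $Y\notin L$, and Theorem \ref{thm-parallel} is proved. \qed

\begin{rem}
Completeness of the leaves alone would not suffice. Let $f=z_1z_3+\frac12z_2z_3^2$, and consider the metric $|dz|^2-|df|^2$ on the domain $\{\sum|f_i|^2<1\}$ in $\C^3$. Its curvature is $f_{ik}\overline{f_{js}}/(1-\sum|f_i|^2)$, so its bisectional curvature is nonnegative. The Ricci kernel is spanned by $z_3\partial_1-\partial_2$. It has complete leaves but is not parallel. The sign of the curvature also matters: $|dz|^2+|df|^2$ is complete on $\C^3$, has nonpositive bisectional curvature, and has the same nonparallel Ricci kernel. Developable examples of this last kind are well known; see \cite{WZ1}.
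\end{rem}

\section{Proof of Theorem \ref{thm-main}}

We combine Theorem \ref{thm-parallel} with four known results. In (i)--(iii), $M$ is a complete noncompact K\"ahler manifold with nonnegative bisectional curvature. Time is normalized so that the heat operator on functions is $\partial_t-g^{i\bar j}\partial_i\partial_{\bar j}$, and $p_t(x,y)$ is the heat kernel.

\begin{enumerate}
\item[(i)] (Ni-Tam \cite[Theorem 0.4]{NT1}.) If $M$ is simply connected, it is the product of a compact manifold and a manifold on which the average of the scalar curvature over $B(o,s)$ is at most $C/s$. In particular, the averages of $S$ over the balls $B(o,s)\subset M$ are bounded.

\item[(ii)] (Ni-Tam \cite[Theorem 4.1, Lemma 3.2 and the proof of Theorem 5.1]{NT2}.) Let $\rho\ge0$ be a closed $(1,1)$-form such that the average of $\|\rho\|$ over $B(o,s)$ is $o(s^2)$. Then the Hodge-Laplace heat equation has a solution $\beta(t)\ge0$, $t\ge0$, which is closed and satisfies $\beta(0)=\rho$ and
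\[
\|\beta\|(x,t)\le\int_Mp_t(x,y)\|\rho\|(y)\,dy .
\]
Because $\beta$ is closed, $\partial_t\beta=\iddbar\sigma$, where $\sigma=\tr\beta$.

\item[(iii)] (Ni \cite[Theorem 1.1]{Ni}, specialized to closed forms.) If such a solution has polynomial growth, uniformly for $t\in[\e,1]$ for each $\e>0$, then for $0<t<1$ and every $(1,0)$ vector $X$,
\[
\sigma_t+2\re(X\sigma)+\beta(X,\bar X)+\sigma/t\ge0 .
\]

\item[(iv)] (The strong maximum principle; see \cite[Section 8]{Ham}, \cite{Cao} and \cite[Section 2]{NT1}.) Let $\beta\ge0$ be either a solution of the Hodge-Laplace heat equation on $(1,1)$-forms, or the Ricci form of a K\"ahler-Ricci flow. Assume that the bisectional curvature is nonnegative. Then $\rank\beta(x,t)\ge\rank\beta(y,s)$ for all $x,y$ and all $t>s$, and $\ker\beta(t)$ is parallel for all small $t>0$. The proof is local and needs no bound on $\beta$ or on the curvature.
\end{enumerate}

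\begin{proof}[Proof of Theorem \ref{thm-main}]
We may assume that $M$ is simply connected and that $0<r<n$. The compact case is known \cite{HSW,Yu}, so let $M$ be noncompact. By (i) and (ii), the Ricci form $\rho$ has a heat deformation
\begin{equation}\label{eqn-beta}
\beta(t)=\rho+\iddbar\int_0^t\sigma(\cdot,s)\,ds\ \ge\ 0 .
\end{equation}
Fix $o\in\Omega$ and $T\in L_o$. The main point is to show that $\beta(t)(T,\bar T)=0$ for $0<t<1$.

By Theorem \ref{thm-parallel}, $L$ is parallel on $\Omega$, and the curvature acts trivially on it. So $T$ extends to a parallel field on a ball $B(o,\delta)\Subset\Omega$. For $\lambda\in\C$ and $x$ in this ball, put
\[
\Psi_\lambda(x)=\exp_x(\lambda T+\overline{\lambda T}),\qquad \phi(\lambda)=\Psi_\lambda(o).
\]
The geodesics involved stay in leaves of $L$, so the Jacobi equation shows that $d\Psi_\lambda$ is parallel transport. Thus $\Psi_\lambda$ is a local isometry from $B(o,\delta)$ onto $B(\phi(\lambda),\delta)$. In particular, $S$ is bounded on these balls, uniformly in $\lambda$. The curve $\phi$ is holomorphic, $\phi^*\rho=0$, and $d(o,\phi(\lambda))\le C|\lambda|$.

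Write $d_x=1+d(o,x)$. The Li-Yau upper bound \cite{LY} and volume comparison give
\[
p_t(x,y)\le Ct^{-n}d_x^{2n}e^{-d(x,y)^2/(Ct)}\qquad(0<t\le1).
\]
By (i), $\int_{B(x,s)}S\le C(d_x+s)^{2n}$. Hence (ii) gives $\sigma(x,t)\le Ct^{-n}d_x^{4n}$, so (iii) applies. Splitting the integral in (ii) at distance $\delta$ from $\phi(\lambda)$, we also obtain, for some $c>0$,
\begin{equation}\label{eqn-sigma}
\sigma(\phi(\lambda),t)\le C+C(1+|\lambda|)^{4n}e^{-c/t}\qquad(0<t\le1).
\end{equation}

Let $u(\lambda,t)=\int_0^t\sigma(\phi(\lambda),s)\,ds$. By \eqref{eqn-beta}, $u_{\lambda\bar\lambda}=\beta(t)(\phi',\overline{\phi'})$. Put $t=e^{\zeta+\bar\zeta}$. The Levi form of $u$ as a function of $(\lambda,\zeta)$, evaluated on $t\kappa\,\partial_\lambda+\partial_\zeta$, is
\[
t^2\bigl(\sigma_t+2\re(X\sigma)+\beta(X,\bar X)+\sigma/t\bigr),\qquad X=\kappa\phi' .
\]
By (iii), $u$ is plurisubharmonic in $(\lambda,\zeta)$ for $\re\zeta<0$. Consequently
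\[
I(a,\tau)=\frac1{2\pi}\int_0^{2\pi}u(e^{a+\sqrt{-1}\vartheta},e^\tau)\,d\vartheta
\]
is convex on $\mathbb R\times(-\infty,0)$. By \eqref{eqn-sigma},
\[
I(a,-2\log a)\le C+Ce^{4na-ca^2}\le C'\qquad(a\ge2).
\]

We finish with a convexity argument of the kind used by Lelong for the growth of entire functions \cite{LG}. Fix $a_1>0$ and $\tau_1<0$. For large $a$, put $\e=a_1/a$ and write
\[
(a_1,\tau_1)=(1-\e)(0,\tau_a)+\e\,(a,-2\log a).
\]
Then $\tau_a\to\tau_1$ as $a\to\infty$, and convexity gives $I(a_1,\tau_1)\le I(0,\tau_1)$. So the circle means of the subharmonic function $u(\cdot,t)$ are bounded, and $u(\cdot,t)$ is harmonic. Hence $\beta(t)(T,\bar T)=0$.

We have shown that $L_o\subset\ker\beta(o,t)$. By (iv), $\beta(t)$ has rank at least $r$, and for small $t>0$ its kernel is parallel. This kernel is therefore the parallel distribution $F$ on $M$ with $F_o=L_o$, which does not depend on $t$. Letting $t\to0$ gives $\Ric|_F=0$, so the curvature vanishes on $F$. By the de Rham decomposition theorem, $M=\C^{n-r}\times N^r$ holomorphically and isometrically. The Ricci curvature of $N$ is positive at the image of $o$.
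\end{proof}

\section{Proof of Theorem \ref{thm-flow}}

Once the initial metric is known to split, two local estimates make Yu's argument available. Let $g(t)$ be a complete K\"ahler-Ricci flow with nonnegative bisectional curvature, and let $B_t$ denote its metric balls.

\begin{enumerate}
\item[(v)] (Lee-Tam \cite[Section 4]{LT1}, \cite[Section 5]{LT2}; this is the K\"ahler form of an estimate of Perelman and Simon-Topping.) Suppose that $B_0(x,1)$ has $g(0)$-volume at least $v>0$. Then $|Rm|\le a/t$ on $B_t(x,c)$ for all $t\le t_0$ at which the flow is defined, where $a,c,t_0>0$ depend only on $n$ and $v$.

\item[(vi)] (Chen \cite[Corollary 3.2]{Chen}.) Suppose that $|Rm|\le s^{-2}$ on $B_0(x,s)$ at time $0$, and that $|Rm|\le a/t$ on $B_t(x,s)$ for $0<t\le t_0$. Then $|Rm|(x,t)\le C(n,a)s^{-2}$ for $0\le t\le t_0$.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm-flow}]
We may assume that $M$ is simply connected and $r<n$. By (iv), $\rank R_{i\bar j}(x,t)\ge r$ for $t>0$, and the Ricci rank of $g(t)$ is nondecreasing in $t$. The set of times at which the Ricci rank is at most $r$ is closed. Since the flow may be restarted at any such time, it suffices to show that the Ricci rank is at most $r$ for small $t>0$.

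By Theorem \ref{thm-main}, $(M,g(0))=\C^{n-r}\times N$. Fix $y\in N$ and let $\Pi=\C^{n-r}\times\{y\}$. The unit balls of $g(0)$ centered on $\Pi$ are all isometric. So (v) and (vi) give $t_0>0$ such that $S$ is bounded on $\Pi\times[0,t_0]$.

We now argue as in \cite{Yu}. Along the flow,
\[
\rho(t)=\rho(0)+\iddbar\int_0^tS(\cdot,s)\,ds ,
\]
and $\rho(0)|_\Pi=0$. For $t\le t_0$ the integral is thus a bounded plurisubharmonic function on $\Pi$, hence constant. So $\rho(t)|_\Pi=0$, and $\rho(t)$ has rank at most $r$ at the points of $\Pi$. By (iv), it has rank at most $r$ everywhere for $t<t_0$.
\end{proof}

\end{document}
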